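\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Hg}{\mathbb{H}_g}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title{On the density of typical Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the typical Hodge locus of a subvariety of a Shimura variety of abelian type is either empty or analytically dense. This settles a conjecture of Baldi, Klingler and Ullmo for all families of abelian varieties; it was known when the adjoint Mumford--Tate group is simple. In particular, two Hodge generic subvarieties of $\mathcal{A}_g$ of complementary dimensions carry a dense set of pairs of isogenous Hodge generic abelian varieties.
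\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S=\Gamma\backslash D$ be a connected Shimura variety, attached to an adjoint group $G$ over $\Q$ and a torsion free arithmetic subgroup $\Gamma$. Let $V\subset S$ be a closed irreducible complex subvariety. We assume that $V$ is {\it Hodge generic}, that is, contained in no strict special subvariety of $S$. Following Baldi, Klingler and Ullmo \cite{BKU}, say that an irreducible component $Y$ of the intersection of $V$ with a special subvariety $Z\subsetneq S$ is {\it typical} if
$$\dim Y=\dim V+\dim Z-\dim S$$
and if $Z$ is the smallest special subvariety containing $Y$. The union of the typical components is the {\it typical Hodge locus} of $V$. The same definition applies to the period image of any polarized variation of integral Hodge structure, and \cite[Conjecture 2.7]{BKU} predicts that this locus is dense as soon as it is not empty. Here and below, density refers to the analytic topology.
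\bigskip

The first requirement in the definition is a matter of transversality. Its study goes back to Green \cite[Prop.~17.20]{voisin}, and it is now well understood through the work of Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES}. The second requirement is harder. When $Y$ is a point, one has to show that it carries no unexpected Hodge tensor, although such tensors may have arbitrarily large norm. This would follow from the Zilber--Pink conjecture. Baldi, Binyamini, Daw and Urbanik \cite[Theorem 1.4]{BBDU} have recently proved the conjecture of \cite{BKU} when $S$ is of abelian type and $G$ is $\Q$-simple. Our main result removes the latter hypothesis.

\begin{theorem}\label{main}
Let $V$ be a Hodge generic subvariety of a Shimura variety of abelian type. Then the typical Hodge locus of $V$ is either empty or dense in $V$.
\end{theorem}

The theorem covers the period image of any family of abelian varieties, and of any direct sum of variations of weight one or of K3 type. It follows from a more precise statement. Write $\pi:D\rightarrow S$ for the uniformization. If $Z=\pi(D_M)$ is special, its {\it Hecke translates} are the special subvarieties $\pi(\gamma D_M)$, $\gamma\in G(\Q)^+$. Each quotient $G'$ of $G$ over $\Q$ defines a morphism $p:S\rightarrow S'=\Gamma'\backslash D'$, where $\Gamma'$ is the image of $\Gamma$. We call it a {\it projection} of $S$.

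\begin{theorem}\label{criterion}
Let $V$ be a Hodge generic subvariety of a Shimura variety $S$ of abelian type and let $Z\subsetneq S$ be a special subvariety. The following assertions are equivalent.
\begin{itemize}
\item[(i)] The intersection of $V$ with some Hecke translate of $Z$ has an irreducible component of dimension $\dim V+\dim Z-\dim S$.
\item[(ii)] For every projection $p:S\rightarrow S'$, we have $$\dim p(V)+\dim p(Z)\geq \dim S'.$$
\item[(iii)] For a dense set of smooth points $y\in V$, the smallest special subvariety containing $y$ is a Hecke translate of $Z$, which is smooth and transverse to $V$ at $y$.
\end{itemize}
\end{theorem}

Condition (ii) is the one under which \cite{KU} and \cite{ES} obtain a dense set of points lying on Hecke translates of $Z$. What is new is that these points can be taken Hodge generic in the translates.

The general case does not reduce to the simple one, since a special subvariety of a product need not be a product. The basic example is the diagonal of $\Ag\times\Ag$, where $\Ag$ is the moduli space of principally polarized abelian varieties of dimension $g$.

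\begin{corollary}\label{pairs}
Let $X,Y\subset\Ag$ be Hodge generic subvarieties of positive dimension such that $\dim X+\dim Y\geq\frac{g(g+1)}{2}$. Then the pairs $(A,B)\in X\times Y$ such that $A$ and $B$ are isogenous and have Mumford--Tate group $\GSp_{2g}$ are dense in $X\times Y$.
\end{corollary}

For instance, the Torelli locus and the hyperelliptic locus have complementary dimensions $21$ and $15$ in $\mathcal{A}_8$. We thus get a dense set of pairs of curves of genus $8$, one hyperelliptic and the other not, whose Jacobians are isogenous and have Mumford--Tate group $\GSp_{16}$. Products also allow us to prescribe Hodge tensors in one family while keeping other families generic. The next statement refines \cite[Corollary 1.8]{BBDU} in this way.

\begin{corollary}\label{prym}
Let $F$ be a totally real field of degree $6$. There is a dense set of curves $C\in\mathcal{M}_6$ such that $\End(\mathrm{Jac}(C))\otimes\Q\simeq F$ and such that the Prym varieties of all connected \'etale double covers of $C$ have Mumford--Tate group $\GSp_{10}$.
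\end{corollary}

We do not prove the conjecture of \cite{BKU} outside the abelian type. However, our counting result, Theorem \ref{count}, holds for every polarized variation of Hodge structure. It says that at almost all the isolated Hodge points in a natural family, an unexpected tensor must have more than polynomial size.

\subsection{Outline of the proof}
After cutting and specializing, we may assume that $V$ is defined over $\Qb$ and that $V$ and $Z$ have complementary dimensions. Let $U\subset D$ be a local lift of $V$. For $g$ in a suitable open subset of $G(\R)$, the translate $gD_M$ meets $U$ transversally at a point $x(g)$. Counting Hodge points thus becomes a count of rational points in a homogeneous space, a quantitative use of Green's argument which appears in \cite[Section 3]{tayou} and \cite{TT}. We let $g$ run through about $T^N$ rational elements $\gamma$ indexed by a grid of mesh $1/T$ in $[0,1]^N$.
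\bigskip

If $x(\gamma)$ is not Hodge generic in $\gamma D_M$, then it carries an unexpected Hodge tensor whose size is polynomial in $T$. This rests on two estimates from \cite{BBDU}: a Masser--W\"ustholz theorem for Hodge tensors and a height bound for Hecke correspondences. The idea of feeding these estimates into the Pila--Wilkie theorem is also taken from \cite{BBDU}, and related counts are due to Masser and Zannier \cite{MZ}.
\bigskip

In \cite{BBDU}, the points are counted outside the anomalous locus of $V$, which is a strict closed subset when $G$ is simple. In general this locus can be the whole of $V$, as happens for $X\times Y$ in Corollary \ref{pairs} when $Y\neq\Ag$. We count the parameters $\gamma$ instead. The Pila--Wilkie theorem places the pairs formed by a parameter and a tensor on $O(T^\epsilon)$ semi-algebraic sets. Where such a set is not submersive over the cube, it accounts for only $O(T^{N-1})$ parameters. Elsewhere, the tensor extends to an algebraic function of the parameter, and we show by a monodromy argument that it is then Hodge on the whole of $\gamma D_M$.

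\subsection{Outline of the paper}
Section 2 collects the Hodge theory that we need and produces transverse intersections. Section 3 contains the counting theorem for arbitrary variations. In Section 4 we bound the size of unexpected tensors on abelian varieties over number fields. In Section 5 we pass to complex subvarieties, then prove the theorems and their corollaries.

\subsection{Notations}
For a connected reductive group $G$ over $\Q$, we write $G^+$ for the identity component of $G(\R)$ and we put $G(\Q)^+=G(\Q)\cap G^+$. The height of a point of $\Q^k$ is the largest absolute value of the numerators and denominators of its coordinates, written in lowest terms. Implied constants never depend on the integer $T$.

\section{Hodge data and transversality}

\subsection{General setting}
We refer to \cite{BKU} and \cite{moonen} for the notions recalled here. Consider a polarized variation of integral Hodge structure on a smooth connected quasi-projective variety, with fiber $H$. Let $G\subset\mathrm{GL}(H_\Q)$ be its generic Mumford--Tate group and let $D$ be the $G^+$-orbit which receives the lifted period map. Each $x\in D$ is a morphism $h_x:\mathbb{S}\rightarrow G_\R$ from the Deligne torus, and $\MT(x)$ is the smallest $\Q$-subgroup through which it factors. The domain $D$ is open in a projective variety $\check{D}$ homogeneous under $G(\C)$.

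Let $W$ be a rational representation of $G$ of weight zero. The subspaces $F^0_x\subset W_\C$ of the Hodge filtration form an algebraic vector bundle over $\check{D}$. A vector $w\in W_\R$ is {\it Hodge at} $x\in D$ if it is fixed by $h_x$, which is equivalent to $w\in F^0_x$.
\bigskip

A {\it special subdomain} is an orbit $D_M=M^+x$ with $M=\MT(x)$. It is open in the smooth closed subvariety $\check{D}_M=M(\C)x$ of $\check{D}$. We have $\MT(y)\subset M$ for all $y\in D_M$, and $y$ is {\it Hodge generic in} $D_M$ if equality holds. This amounts to saying that $y$ lies in no smaller special subdomain. These notions do not change if $G$ is replaced by its adjoint group. Throughout the paper, we put
$$n=\dim D\quad\textrm{and}\quad m=\dim D_M.$$

A single representation is enough to detect the points which are not Hodge generic.

\begin{lemma}\label{projector}
Let $W=\End(\End(H_\Q))$. If $x\in D_M$ is not Hodge generic in $D_M$, then some $w\in W$ is Hodge at $x$ but not at every point of $D_M$.
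\end{lemma}
\begin{proof}
The Lie algebra of $\MT(x)$ is a sub-Hodge structure of $\End(H_\Q)$ at $x$. As the latter is polarizable, this Lie algebra is the image of a projector $w\in W$ which is Hodge at $x$. Suppose that $w$ is Hodge on $D_M$. Then $M$ fixes $w$, so it normalizes the connected group $\MT(x)$. All the $M^+$-conjugates of $h_x$ then factor through $\MT(x)$, whence $M=\MT(x)$.
\end{proof}

We call {\it period germ} a connected locally closed complex submanifold $U\subset D$ which is the image, under the lifted period map, of a non-empty open subset of the universal cover of the base. The next lemma is well known.

\begin{lemma}\label{monodromy}
Let $U$ be a period germ. There is a decomposition $G^{\mathrm{ad}}=G_1\times G_2$ over $\Q$, with $D=D_1\times D_2$, and a point $a\in D_2$ with $\MT(a)=G_2$, such that the Zariski closure of $U$ in $\check{D}$ is $\check{D}_1\times\{a\}$.
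\end{lemma}
\begin{proof}
By \cite[Theorem 1]{andre}, the connected algebraic monodromy group is a normal subgroup of the derived group of $G$. Let $G_1$ be its image in $G^{\mathrm{ad}}$ and let $G_2$ be the complementary factor. By the theorem of the fixed part, the $D_2$-component of the period map is a constant $a$. Since $G$ is the generic Mumford--Tate group, $\MT(a)=G_2$. By analytic continuation, $U$ has the same Zariski closure as the image of the whole universal cover. This closure is stable under a finite index subgroup of the monodromy group, hence under $G_1(\C)$, which acts transitively on $\check{D}_1$.
\end{proof}

\subsection{Moving a special subdomain}
We now give two elementary lemmas on the real translates of $D_M$. Two submanifolds of $D$ are said to be transverse at a common point if their tangent spaces there span that of $D$.

\begin{lemma}\label{open}
Let $A$ be an analytic subset of pure dimension $r$ of an open subset of $D$, and let $g_0\in G^+$. Assume that $A\cap g_0D_M$ has dimension at most $e=r+m-n$ at one of its points $x_0$. Then $gD_M$ meets $A$ for all $g\in G^+$ close to $g_0$.
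\end{lemma}
\begin{proof}
The set $I=\{(x,g)\in A\times G(\C),\ g^{-1}x\in\check{D}_M\}$ is locally defined by $n-m$ equations, so its components have dimension at least $\dim G+e$. Its fiber over $g_0$ has dimension at most $e$ at $x_0$. We can therefore find a germ of holomorphic map $f:I\rightarrow\C^e$ such that $(g,f):I\rightarrow G(\C)\times\C^e$ is finite at $(x_0,g_0)$. For dimension reasons, the image of any neighborhood of this point contains a neighborhood of its image. It remains to note that $D_M$ is open in $\check{D}_M$.
\end{proof}

\begin{lemma}\label{sard}
Let $A\subset D$ be a countable union of complex submanifolds $A_i$. Assume that the set of $g\in G^+$ such that $gD_M$ meets $A$ has non-empty interior. Then some $A_i$ is transverse to some $gD_M$ at a common point.
\end{lemma}
\begin{proof}
Since $G^+$ acts transitively on $D$, the set $I_i=\{(x,g)\in A_i\times G^+,\ x\in gD_M\}$ is a real manifold. Its tangent space at $(x,g)$ consists of the pairs $(\xi,Y)\in T_xA_i\times\mathrm{Lie}(G^+)$ such that $\xi-Y\cdot x\in T_x(gD_M)$. Thus the projection $I_i\rightarrow G^+$ is submersive at $(x,g)$ exactly when $A_i$ and $gD_M$ are transverse at $x$. We conclude by Sard's theorem.
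\end{proof}

\subsection{The case of Shimura varieties}
Assume now that $S=\Gamma\backslash D$ is a connected Shimura variety and let $Z=\pi(D_M)$. A {\it branch} of a subvariety $V\subset S$ is a non-empty connected open subset of the inverse image in $D$ of its smooth locus. If $V$ is Hodge generic, its branches are period germs, and by Baire's theorem the points which are Hodge generic in $D$ are dense in each of them.

We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT} in the following form. Let $A\subset D$ be an irreducible analytic germ and let $D_A$ be the smallest weakly special subdomain containing it. Then
\begin{align}\label{axs}
\dim A+\dim D_A\leq \dim A^{\mathrm{Zar}}+\dim\pi(A)^{\mathrm{Zar}},
\end{align}
where the Zariski closures are taken in $\check{D}$ and in $S$. The argument below is that of \cite{KU} and \cite{ES}.

\begin{proposition}\label{transverse}
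Let $V\subset S$ be Hodge generic. Then condition {\rm (i)} of Theorem \ref{criterion} implies condition {\rm (ii)}. If {\rm (ii)} holds, then every branch $U$ of $V$ contains a point $x_0$, Hodge generic in $D$, at which $U$ is transverse to $g_0D_M$ for some $g_0\in G^+$.
\end{proposition}
\begin{proof}
Put $r=\dim V$ and $e=r+m-n$. For a projection $p:S\rightarrow S'$, write $r'$, $m'$ and $n'$ for the dimensions of $p(V)$, $p(Z)$ and $S'$, and denote again by $p$ the map $D\rightarrow D'$.

Assume (i). We apply Lemma \ref{open} to $\pi^{-1}(V)$, at a lift of a general point of the given component. It shows that $gD_M$ meets $\pi^{-1}(V)$ for $g$ in a non-empty open subset of $G^+$. Hence $g'p(D_M)$ meets $p(\pi^{-1}(V))$ for $g'$ in a non-empty open subset of $G'^+$. The set $p(\pi^{-1}(V))$ is contained in a countable union of complex submanifolds of dimension at most $r'$. Lemma \ref{sard}, applied in $D'$, gives $r'+m'\geq n'$.
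\bigskip

Assume (ii). Choose $x\in U$ which is Hodge generic in $D$ and at which the restriction to $U$ of each of the finitely many maps $p$ has rank $r'$. Choose $g\in G^+$ such that $x\in gD_M$, and let $A$ be an irreducible component of the germ of $U\cap gD_M$ at $x$. A weakly special subdomain is a fiber of a projection of a special subdomain. Since $x$ is Hodge generic, $D_A$ is therefore a fiber of some $p:D\rightarrow D'$, and $\dim D_A=n-n'$. The fibers of $p$ on $g\check{D}_M$ have dimension $m-m'$, and the fiber of $p$ on $V$ has dimension $r-r'$ at $\pi(x)$. By (\ref{axs}),
$$\dim A\leq (m-m')+(r-r')-(n-n')\leq e.$$
Lemmas \ref{open} and \ref{sard} now provide a point of $U$ at which $U$ is transverse to a translate of $D_M$. The set of such points is open in $U$, because $G^+$ acts transitively on $D$. So it contains a Hodge generic point.
\end{proof}

\section{Hodge tensors of small height}\label{small}

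The purpose of this section is Theorem \ref{count}. The variation of Hodge structure is again arbitrary. We fix a period germ $U$ of dimension $d=n-m\geq 1$ and an element $g_0\in G^+$ such that $U$ and $g_0D_M$ are transverse at a point $x_0$.

\subsection{A family of Hodge points}\label{family}
By the implicit function theorem, there is an open neighborhood $\Omega_\C$ of $g_0$ in $G(\C)$ and a holomorphic map
$$x:\Omega_\C\rightarrow U$$
such that $x(g)$ is the only point of $U\cap g\check{D}_M$ in a fixed neighborhood of $x_0$. We take $\Omega_\C$ so small that this intersection is transverse, and that $x(g)\in gD_M$ for all $g$ in $\Omega=\Omega_\C\cap G^+$.

If $k\in G(\C)$ is close to $1$ and $kx(g)\in U$, then $x(kg)=kx(g)$. As $G(\C)$ acts transitively on $\check{D}$, the map $x$ has a local holomorphic section through every point of $\Omega_\C$, so it is a submersion. For the same reason its restriction $\Omega\rightarrow U$ is a real submersion. Finally, $x(gk)=x(g)$ for $k\in M^+$ close to $1$. Hence the map $\Omega\rightarrow D_M$ given by $g\mapsto g^{-1}x(g)$ is a submersion too.

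\begin{lemma}\label{param}
Let $\Omega'$ be a non-empty open subset of $\Omega$. There is a rational map $\psi:\mathbb{A}^N\dashrightarrow G$ over $\Q$ which is defined and submersive at every point of the cube $B=[0,1]^N$ and satisfies $\psi(B)\subset\Omega'$.
\end{lemma}
\begin{proof}
The group $G$ is unirational over $\Q$ by \cite[18.2]{borel}. Let $\psi_0:\mathbb{A}^N\dashrightarrow G$ be dominant and let $t_1\in\Q^N$ be a point where it is defined and submersive. Since $G(\Q)$ is dense in $G(\R)$ by \cite[Theorem 7.7]{PR}, there is $\gamma_1\in G(\Q)$ with $\gamma_1\psi_0(t_1)\in\Omega'$. We take $\psi(t)=\gamma_1\psi_0(t_1+t/q)$ for a large integer $q$.
\end{proof}

Fix such a map $\psi$. We write $\gamma_t=\psi(t)$ and $x_t=x(\gamma_t)$. The map $t\mapsto x_t$ is a holomorphic submersion from a complex neighborhood of $B$ to $U$. For an integer $T\geq 2$, let
$$B_T=B\cap T^{-1}\Z^N,$$
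a set with $(T+1)^N$ elements. For $t\in B_T$, the translate $\gamma_tD_M$ is a special subdomain containing $x_t$.

\begin{definition}
Let $W$ be a rational representation of $G$ of weight zero and let $t\in B\cap\Q^N$. A vector $w\in W$ is {\it unexpected at} $t$ if it is Hodge at $x_t$ but not at every point of $\gamma_tD_M$.
\end{definition}

\subsection{Algebraic families of Hodge tensors}
A {\it Nash map} is a map which is real analytic and semi-algebraic. We show here that an unexpected vector cannot be extended to a Nash family of real Hodge tensors. Let $D=D_1\times D_2$ and $a$ be as in Lemma \ref{monodromy}, and put $n_1=\dim D_1$.

\begin{proposition}\label{nash}
Let $s\in\Q^N$ be an interior point of $B$. Let $t\mapsto w(t)$ be a Nash map from a neighborhood of $s$ in $\R^N$ to $W_\R$ such that $w(t)$ is Hodge at $x_t$ for all $t$. If $w(s)$ is rational, then it is Hodge at every point of $\gamma_sD_M$.
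\end{proposition}
\begin{proof}
The map $w$ extends to a holomorphic map near $s$ in $\C^N$ whose coordinates are algebraic functions. By analytic continuation, $w(t)\in F^0_{x_t}$ for complex $t$ as well. Choose a complex affine subspace $L$ of dimension $d$ through $s$ such that $t\mapsto x_t$ is a local isomorphism from $L$ to $U$ at $s$. Consider the algebraic variety
$$Y=\{(t,y)\in L\times(\check{D}_1\times\{a\}),\ \psi\textrm{ is defined at $t$ and } y\in\psi(t)\check{D}_M\}.$$
Near $(s,x_s)$ it is defined by $n-m=d$ equations. By transversality, their differentials are already independent on $\{0\}\times T_{x_s}U$. Hence $Y$ is smooth of dimension $n_1$ at this point. Let $Y_0$ be a smooth irreducible affine neighborhood of $(s,x_s)$ in $Y$.

Near $(s,x_s)$, the condition $w(t)\in F^0_y$ is the vanishing of finitely many holomorphic functions on $Y_0$ which are algebraic over $\C(Y_0)$. Suppose that one of them, say $f$, is not identically zero. It satisfies an equation $c_kf^k+\dots+c_1f+c_0=0$, where the $c_i$ are regular on $Y_0$ and $c_0\neq 0$. Its zeros then lie in the hypersurface $\{c_0=0\}$, of dimension $n_1-1$. But $f$ vanishes at the points $(t,x_t)$ for $t\in L$ close to $s$, and their second coordinates fill an open subset of $U$. So the Zariski closure of $U$ has dimension less than $n_1$, which contradicts Lemma \ref{monodromy}.

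We conclude that $w(t)\in F^0_y$ for all $(t,y)\in Y$ close to $(s,x_s)$. In particular, $w(s)$ is Hodge on a neighborhood of $x_s$ in $\gamma_sD_M\cap(D_1\times\{a\})$. Since $U\subset D_1\times\{a\}$, this last intersection is transverse at $x_s$. The proposition follows from Lemma \ref{fiber} below, applied to the special subdomain $\gamma_sD_M$.
\end{proof}

\begin{lemma}\label{fiber}
Let $D_P$ be a special subdomain which is transverse to $D_1\times\{a\}$ at a point $y$. If a rational vector $w\in W$ is Hodge on a neighborhood of $y$ in $E=D_P\cap(D_1\times\{a\})$, then it is Hodge on $D_P$.
\end{lemma}
\begin{proof}
Let $P'$ be the identity component of the stabilizer of $w$ in $P$. It is defined over $\Q$ and contains the image of $h_y$. Its image in $G_2$ therefore contains $\MT(a)=G_2$. So the tangent space at $y$ of the orbit $O=P'^+y\subset D_P$ surjects onto $T_aD_2$.

We claim that $T_yO$ contains $T_yE$. Write a tangent vector to $E$ as $X\cdot y$ with $X\in\mathrm{Lie}(P)_\R$. Differentiating the condition $w\in F^0$ along $E$ gives $Xw\in F^0_y$. As $Xw$ is real, it has type $(0,0)$ at $y$. Hence $Xw=X^{0,0}w$, where $X^{0,0}\in\mathrm{Lie}(P)_\R$ is the component of $X$ of type $(0,0)$. Thus $X-X^{0,0}$ belongs to $\mathrm{Lie}(P')_\R$. Since $X^{0,0}\cdot y=0$, this proves the claim.

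Now $T_yE$ is the kernel of $T_yD_P\rightarrow T_aD_2$. It follows that $T_yO=T_yD_P$, so that $O$ is open in $D_P$. The vector $w$ is Hodge on $O$, hence on the connected manifold $D_P$.
\end{proof}

\subsection{The counting theorem}
A semi-algebraic subset of $\R^k$ has {\it complexity at most} $c$ if it is a Boolean combination of sign conditions on at most $c$ polynomials of degree at most $c$. We use the theorem of Pila and Wilkie \cite{PW} in its version with blocks, as formulated for subanalytic sets by Binyamini and Novikov \cite{BN}; see also \cite[Theorem 3.6]{pila}.

\begin{theorem}\label{pw}
Let $\Sigma\subset\R^k$ be a bounded subanalytic set and let $\epsilon>0$. There is a constant $c$ such that, for every integer $R\geq 1$, one can find at most $cR^\epsilon$ semi-algebraic sets $S_\alpha\subset\R^k$ of complexity at most $c$ with the following property. Every rational point $z\in\Sigma$ of height at most $R$ belongs to some $S_\alpha$ whose germ at $z$ is contained in $\Sigma$.
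\end{theorem}

By cell decomposition, we may assume, after increasing $c$, that the $S_\alpha$ are Nash submanifolds. Fix a basis of $W$. Let $W_\Z$ be the lattice that it spans and let $\|\cdot\|$ be the corresponding maximum norm.

\begin{theorem}\label{count}
For every integer $A\geq 1$ and every $\epsilon>0$, the number of $t\in B_T$ at which there is an unexpected vector $w\in W_\Z$ with $\|w\|\leq T^A$ is $O_{A,\epsilon}(T^{N-1+\epsilon})$.
\end{theorem}
\begin{proof}
The set
$$\Sigma=\{(t,w)\in B\times W_\R,\ \|w\|\leq 1,\ w\in F^0_{x_t}\}$$
is compact and semi-analytic. If $t$ and $w$ are as in the statement, then $z=(t,w/\|w\|)$ is a rational point of $\Sigma$ of height at most $T^A$. Theorem \ref{pw}, applied with $\epsilon/A$, gives $O(T^\epsilon)$ Nash submanifolds $S_\alpha$ of bounded complexity. Choose $\alpha$ such that $z\in S_\alpha$ and the germ of $S_\alpha$ at $z$ lies in $\Sigma$.

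The projection $S_\alpha\rightarrow\R^N$ is not submersive at $z$. Otherwise $t$ would be an interior point of $B$ and there would be a local Nash section through $z$. By Proposition \ref{nash}, the vector $w$ would then be Hodge on $\gamma_tD_M$.

So $t$ is a critical value of this projection. The set of critical values is semi-algebraic of bounded complexity, by the Tarski--Seidenberg theorem, and it has empty interior, by Sard's theorem. It is therefore contained in the zero set of a non-zero polynomial whose degree $b$ is bounded independently of $T$ and $\alpha$. Such a polynomial has at most $b(T+1)^{N-1}$ zeros in $B_T$. Summing over $\alpha$ gives the theorem.
\end{proof}

\section{Arithmetic estimates}\label{arith}

We now show that, for abelian varieties over number fields, the restriction on $\|w\|$ in Theorem \ref{count} is harmless.

\subsection{The estimates of Baldi, Binyamini, Daw and Urbanik}
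From now on, $\Ag=\Lambda\backslash\Hg$, where $\Lambda\subset\Sp_{2g}(\Z)$ is the principal congruence subgroup of level $3$. Let $\varpi:\Hg\rightarrow\Ag$ be the covering map. We take $H=\Z^{2g}$ and $W_\Z=\End(\End(H))$. The symplectic form on $H$ induces an integral polarization $Q_W$ on $W_\Z$, which is positive definite on Hodge tensors.

\begin{theorem}[{\cite[Theorem 4.1]{BBDU}}]\label{mw}
There are constants $c,\kappa>0$ such that, for every principally polarized abelian variety $A$ of dimension $g$ over a number field $K\subset\C$, the lattice of Hodge tensors of $A$ in $W_\Z$ has discriminant at most
$$c\max([K:\Q],h_F(A))^{\kappa}$$
with respect to $Q_W$. Here $h_F$ is the stable Faltings height.
\end{theorem}

Embed $\Ag$ in a projective space by a large power of the Hodge bundle, and $\Ag\times\Ag$ in $\mathbb{P}^k$ by the Segre map. The degree and the Chow height $h$ of a subvariety are those of its closure. The Chow height is non-negative, and for a point it is the logarithmic Weil height. The arithmetic B\'ezout theorem (\cite[Theorem 3]{philippon}, see \cite[Theorem 2.1]{BBDU}) states that the irreducible components $Y_i$ of the intersection of two irreducible subvarieties $X_1,X_2\subset\mathbb{P}^k$ over $\Qb$ satisfy
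\begin{align}\label{bezout}
\sum_i h(Y_i)\leq h(X_1)\deg X_2+h(X_2)\deg X_1+3k^2\deg X_1\deg X_2.
\end{align}

For $\gamma\in\GSp_{2g}(\Q)^+$, let $\mathcal{T}_\gamma\subset\Ag\times\Ag$ be the Hecke correspondence formed by the points $(\varpi(\gamma u),\varpi(u))$, $u\in\Hg$. All the $\mathcal{T}_\gamma$ are defined over a fixed number field by \cite[Lemma 4.3]{orr}.

\begin{theorem}[{\cite[Theorem 1.6]{BBDU}}]\label{hecke}
There is a constant $c$ such that $h(\mathcal{T}_\gamma)\leq c\deg(\mathcal{T}_\gamma)\log\deg(\mathcal{T}_\gamma)$ for all $\gamma$.
\end{theorem}

Suppose that $q\gamma$ and $q\gamma^{-1}$ are integral matrices, for an integer $q\geq 1$. Then $\Lambda_\gamma=\Lambda\cap\gamma^{-1}\Lambda\gamma$ contains the principal congruence subgroup of level $3q^2$. The two maps from the Baily--Borel compactification of $\Lambda_\gamma\backslash\Hg$ to that of $\Ag$ are finite of degree $[\Lambda:\Lambda_\gamma]$, and they pull back the Hodge bundle to the same $\Q$-line bundle. Hence
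\begin{align}\label{degree}
\deg\mathcal{T}_\gamma=O(q^{8g^2}).
\end{align}

\subsection{The size of unexpected tensors}
We assume now that $(G,D)$ is of Hodge type: $D\subset\Hg$ is a special subdomain and $G\subset\GSp_{2g}$ is its generic Mumford--Tate group. Let $\Gamma=\Lambda\cap G^+$ and $S=\Gamma\backslash D$. The natural morphism $S\rightarrow\Ag$ is finite and defined over $\Qb$.

\begin{proposition}\label{overQ}
Let $V\subset S$ be a Hodge generic subvariety of dimension $n-m\geq 1$, defined over $\Qb$. Let $U$ be a branch of $V$ which is transverse to $g_0D_M$ at a point $x_0$, and keep the notations of Section \ref{family}. Then every non-empty open subset of $\Omega$ contains an element $\gamma\in G(\Q)^+$ such that $x(\gamma)$ is Hodge generic in $\gamma D_M$.
\end{proposition}
\begin{proof}
Let $V^\flat$ and $Z^\flat$ be the images of $V$ and $D_M$ in $\Ag$. Fix a number field $K\subset\C$ over which these two varieties, the universal abelian scheme and all the $\mathcal{T}_\gamma$ are defined. The maps from $\Omega$ to $U$ and to $D_M$ considered in Section \ref{family} are open. So the given open set contains a smaller one $\Omega'$ on which their composites with $\varpi$ take values in the smooth loci of $V^\flat$ and $Z^\flat$. Choose $\psi$ as in Lemma \ref{param} for this $\Omega'$.

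We claim that there is an integer $A$ with the following property: if $t\in B_T$ and $x_t$ is not Hodge generic in $\gamma_tD_M$, then there is an unexpected vector $w\in W_\Z$ at $t$ with $\|w\|\leq T^A$. By Theorem \ref{count}, the claim shows that only $O(T^{N-1+\epsilon})$ of the $(T+1)^N$ points of $B_T$ are of this kind, which proves the proposition.
\bigskip

Say that a quantity is {\it polynomial} if it is at most $T^{c}$ for a constant $c$ independent of $T\geq 2$ and $t\in B_T$. Let $t$ be as in the claim and write $\gamma=\gamma_t$, $x=x_t$ and $u=\gamma^{-1}x\in D_M$. The entries of $\gamma$ and $\gamma^{-1}$ are fixed rational functions of $t$, so they have a polynomial common denominator $q$. The point
$$P=(\varpi(x),\varpi(u))$$
belongs to $\mathcal{T}_\gamma\cap(V^\flat\times Z^\flat)$. By the choice of $\Omega'$, the inverse image of $V^\flat\times Z^\flat$ in $\Hg\times\Hg$ coincides with $U\times D_M$ near $(x,u)$. Near the same point, the inverse image of $\mathcal{T}_\gamma$ is the union of the graphs of the finitely many $\gamma'\in\Lambda\gamma\Lambda$ such that $\gamma'u=x$. For each of them, $\delta=\gamma'\gamma^{-1}$ is an element of $\Sp_{2g}(\Q)$ which fixes $x$, and $q^2\delta$ is integral. We distinguish two cases.
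\bigskip

Suppose first that some such $\delta$ does not fix $\gamma D_M$ pointwise. Let $w\in W_\Z$ be the left multiplication by $q^2\delta$ on $\End(H)$. It is Hodge at a point of $\Hg$ exactly when $\delta$ fixes this point, so it is unexpected at $t$. The point $x$ stays in a compact set, hence so does its stabilizer in $\Sp_{2g}(\R)$. Thus $\|w\|=O(q^2)$, and the claim holds in this case.
\bigskip

Suppose now that every such $\delta$ fixes $\gamma D_M$ pointwise. Then every $\gamma'$ agrees with $\gamma$ on $D_M$. As $x$ is isolated in $U\cap\gamma D_M$, the point $P$ is isolated in $\mathcal{T}_\gamma\cap(V^\flat\times Z^\flat)$. It is therefore algebraic, and its conjugates over $K$ are also isolated points of this intersection. By B\'ezout's theorem and (\ref{degree}), the degree $[K(P):K]$ is polynomial. By (\ref{bezout}), (\ref{degree}) and Theorem \ref{hecke}, so is $h(P)$.

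The Faltings height of the abelian variety corresponding to $\varpi(x)$ is $O(1+h(P))$ by \cite[Section 3]{faltings}. By Theorem \ref{mw}, the lattice $L\subset W_\Z$ of vectors which are Hodge at $x$ has polynomial discriminant. The form $Q_W$ is integral and positive definite on $L$, so its successive minima are at least $1$. By Minkowski's second theorem, $L_\Q$ has a basis of vectors $w_i\in L$ such that $Q_W(w_i,w_i)$ is polynomial. This number is the square of the Hodge norm of $w_i$ at $x$. Since $x$ stays in a compact set, $\|w_i\|$ is polynomial as well. By Lemma \ref{projector}, applied to $\gamma D_M$, one of the $w_i$ is unexpected at $t$. This proves the claim.
\end{proof}

\section{End of the proof and applications}

It remains to remove the restrictions on the field of definition and on the dimension of $V$ in Proposition \ref{overQ}.

\subsection{Reduction to number fields}
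Given an abelian scheme over an irreducible variety $X$ over $\Qb$, the points of $X(\Qb)$ at which the Mumford--Tate group is the generic one are dense in $X(\C)$. This is a consequence of Hilbert's irreducibility theorem, by an argument of Serre and Noot \cite{noot}; see \cite[Theorem 1.3]{BBU} for a more general result.

\begin{proposition}\label{overC}
Let $S$ be of Hodge type as in Section \ref{arith} and let $V\subset S$ be a Hodge generic complex subvariety of dimension $n-m\geq 1$. Let $U$ be a branch of $V$ which is transverse to $g_0D_M$ at a point $x_0$. Then there are elements $\gamma\in G(\Q)^+$ arbitrarily close to $g_0$ such that $x(\gamma)$ is Hodge generic in $\gamma D_M$.
\end{proposition}
\begin{proof}
Spreading out $V$, we find a smooth irreducible variety $X$ over $\Qb$, a closed irreducible subvariety $\mathcal{V}\subset X\times S$ over $\Qb$, and a point $\eta\in X(\C)$ lying in no strict $\Qb$-subvariety, such that $\mathcal{V}_\eta=V$. After shrinking $X$, the morphism $\mathcal{V}\rightarrow X$ is flat with geometrically integral fibers. It is smooth at $(\eta,\pi(x_0))$.

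By the implicit function theorem, there are a connected open neighborhood $\Delta$ of $\eta$ in $X(\C)$, an open neighborhood $\Omega_0\subset\Omega$ of $g_0$, which we may take as small as we wish, and an analytic map $(b,g)\mapsto x(b,g)$ from $\Delta\times\Omega_0$ to $D$ with the following properties. We have $x(\eta,g)=x(g)$, and $x(b,g)$ is a point of transverse intersection of $gD_M$ with a branch of $\mathcal{V}_b$.

The result recalled above gives a point $(b,y)\in\mathcal{V}(\Qb)$ with $b\in\Delta$ such that $y$ is Hodge generic in $S$. The variety $\mathcal{V}_b$ is then Hodge generic and defined over $\Qb$. By Proposition \ref{overQ}, there is $\gamma\in\Omega_0\cap G(\Q)$ such that $x(b,\gamma)$ is Hodge generic in $\gamma D_M$.
\bigskip

Let $\widetilde{Z}$ be the quotient of $\gamma D_M$ by $\Gamma\cap\gamma M^+\gamma^{-1}$. It is a smooth connected Shimura variety. Its special subvarieties and the morphism $\widetilde{Z}\rightarrow S$ are defined over $\Qb$. The points $x(b',\gamma)$, $b'\in\Delta$, define an analytic section $\sigma$ over $\Delta$ of the morphism
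$$\mathcal{V}\times_S\widetilde{Z}\rightarrow X.$$
By transversality, this morphism is \'etale along $\sigma(\Delta)$. So $\sigma(\Delta)$ lies in a single irreducible component $\mathcal{C}$ of the source, and $\dim\mathcal{C}=\dim X$. Since $\sigma(\eta)$ lies above $\eta$, it belongs to no strict $\Qb$-subvariety of $\mathcal{C}$.

If $x(\gamma)=x(\eta,\gamma)$ were not Hodge generic in $\gamma D_M$, then $\sigma(\eta)$ would map to a strict special subvariety of $\widetilde{Z}$. The whole of $\mathcal{C}$ would then map to this subvariety, and so would $\sigma(b)$. This contradicts the choice of $\gamma$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{criterion}]
It is clear that (iii) implies (i), and (i) implies (ii) by Proposition \ref{transverse}. Assume (ii) and let $U$ be a branch of $V$. It is enough to find $x\in U$ and $\gamma\in G(\Q)^+$ such that $x$ is Hodge generic in $\gamma D_M$ and $U$ is transverse to $\gamma D_M$ at $x$. Indeed, any $\Gamma$-translate of $\gamma D_M$ which passes through $x$ then contains $\gamma D_M$, so is equal to it. Hence $\pi(\gamma D_M)$ is smooth and transverse to $V$ at $\pi(x)$, and it is the smallest special subvariety containing this point.
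\bigskip

As $S$ is of abelian type, there is a datum $(\widetilde{G},D)$ of Hodge type whose adjoint group is $G$. Let $\widetilde{S}=\widetilde{\Gamma}\backslash D$ be the corresponding variety, as in Section \ref{arith}. The image of $\widetilde{\Gamma}$ in $G$ is commensurable with $\Gamma$, so $S$ and $\widetilde{S}$ have a common finite cover. After shrinking $U$, we may thus view it as a branch of a Hodge generic subvariety of $\widetilde{S}$, which still satisfies (ii). The special subdomains are unchanged and $\widetilde{G}(\Q)^+$ maps to $G(\Q)^+$. So we may assume that $S$ is of Hodge type as in Section \ref{arith}.

Let $x_0\in U$ and $g_0$ be given by Proposition \ref{transverse}. Choose a complement $E\subset T_{x_0}U$ of $T_{x_0}(g_0D_M)$ in $T_{x_0}D$. Cutting $V$ by suitable hypersurfaces through $\pi(x_0)$, we obtain an irreducible subvariety $V'\subset V$ of dimension $n-m$, with a branch $U'\subset U$ whose tangent space at $x_0$ is $E$. This subvariety is Hodge generic, because it contains $\pi(x_0)$. By Proposition \ref{overC}, there are $\gamma\in G(\Q)^+$ and a point $x\in U'$, Hodge generic in $\gamma D_M$, at which $U'$ is transverse to $\gamma D_M$. Then $U$ is transverse to $\gamma D_M$ at $x$ as well.
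\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $V\cap Z$ has a typical component, then assertion (i) of Theorem \ref{criterion} holds for $Z$, hence so does (iii). Let $y$ be a point as in (iii) and let $Z'$ be the smallest special subvariety containing it. The component of $V\cap Z'$ through $y$ has dimension $\dim V+\dim Z'-\dim S$ by transversality. It lies in no special subvariety smaller than $Z'$, since it contains $y$. So $y$ belongs to the typical Hodge locus.
\end{proof}

\subsection{Isogenous pairs and Prym varieties}
We finally turn to the two corollaries. In both proofs we add level structures, which does not affect the statements.

\begin{proof}[Proof of Corollary \ref{pairs}]
The connected algebraic monodromy group of $X$ is a normal subgroup of $\Sp_{2g}$ by \cite[Theorem 1]{andre}. It is not trivial, since $\dim X>0$, so it is equal to $\Sp_{2g}$. The same holds for $Y$. The monodromy of $X\times Y$ is then Zariski dense in $\Sp_{2g}\times\Sp_{2g}$, and $X\times Y$ is Hodge generic in $\Ag\times\Ag$.

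Let $Z$ be the diagonal. It surjects onto each factor, so condition (ii) of Theorem \ref{criterion} reduces to the inequality $\dim X+\dim Y\geq\dim\Ag$. A Hecke translate of $Z$ parametrizes pairs of isogenous abelian varieties and surjects onto each factor. Its Hodge generic points therefore project to Hodge generic points of $\Ag$, and the corollary follows from (iii).
\end{proof}

The example in genus $8$ given in the introduction is a special case, since the hyperelliptic locus has Zariski dense monodromy by \cite{acampo}.

\begin{proof}[Proof of Corollary \ref{prym}]
Over a connected finite cover of $\mathcal{M}_6$, consider the product of the Jacobian and of all the Prym varieties. Let $(G,D)$ be its adjoint generic datum, which is of abelian type, and let $V$ be the closure of the period image. The Jacobian gives a decomposition $G=\mathrm{PGSp}_{12}\times G'$, with $D=\mathbb{H}_6\times D'$. The Prym map dominates $\mathcal{A}_5$, see \cite{beauville}. So each Prym variety defines a surjection $G\rightarrow\mathrm{PGSp}_{10}$. This surjection factors through $G'$, because $\mathrm{PGSp}_{12}$ is simple and has larger dimension.

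Let $D_F\subset\mathbb{H}_6$ be the special subdomain uniformizing a Hilbert modular variety for $F$, and let $Z$ be the image of $D_F\times D'$. It has codimension $21-6=15$. If a projection $p$ retains the factor $\mathbb{H}_6$, then $p(Z)$ has codimension $15$, and $p(V)$ has dimension $15$ by Torelli's theorem. Otherwise $p(Z)$ has codimension $0$. Hence condition (ii) of Theorem \ref{criterion} holds. A Hodge generic point of a rational translate of $D_F\times D'$ projects to Hodge generic points of a rational translate of $D_F$ and of $D'$. The corresponding curve has the required properties.
\end{proof}

\begin{thebibliography}{BBDU26}

\bibitem[A'C79]{acampo}
N.~A'Campo.
\newblock Tresses, monodromie et le groupe symplectique.
\newblock {\em Comment. Math. Helv.}, 54:318--327, 1979.

\bibitem[And92]{andre}
Y.~Andr\'e.
\newblock Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part.
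\newblock {\em Compos. Math.}, 82(1):1--24, 1992.

\bibitem[BBDU26]{BBDU}
G.~Baldi, G.~Binyamini, C.~Daw, and D.~Urbanik.
\newblock On the likelihood of likely intersections.
\newblock arXiv:2612.07478, 2026.

\bibitem[BBU26]{BBU}
G.~Baldi, G.~Binyamini, and D.~Urbanik.
\newblock Algebraic Hodge generic points are dense.
\newblock arXiv:2606.08882, 2026.

\bibitem[BKU24]{BKU}
G.~Baldi, B.~Klingler, and E.~Ullmo.
\newblock On the distribution of the Hodge locus.
\newblock {\em Invent. Math.}, 235(2):441--487, 2024.

\bibitem[Bea77]{beauville}
A.~Beauville.
\newblock Prym varieties and the Schottky problem.
\newblock {\em Invent. Math.}, 41:149--196, 1977.

\bibitem[BN17]{BN}
G.~Binyamini and D.~Novikov.
\newblock The Pila--Wilkie theorem for subanalytic families: a complex analytic approach.
\newblock {\em Compos. Math.}, 153:2171--2194, 2017.

\bibitem[Bor91]{borel}
A.~Borel.
\newblock {\em Linear algebraic groups}.
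\newblock Springer-Verlag, second edition, 1991.

\bibitem[ES22]{ES}
S.~Eterovi\'c and T.~Scanlon.
\newblock Likely intersections.
\newblock arXiv:2211.10592, 2022.

\bibitem[Fal83]{faltings}
G.~Faltings.
\newblock Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
\newblock {\em Invent. Math.}, 73:349--366, 1983.

\bibitem[KU25]{KU}
N.~Khelifa and D.~Urbanik.
\newblock Existence and density of typical Hodge loci.
\newblock {\em Math. Ann.}, 391(1):819--842, 2025.

\bibitem[MZ20]{MZ}
D.~Masser and U.~Zannier.
\newblock Abelian varieties isogenous to no Jacobian.
\newblock {\em Ann. of Math. (2)}, 191:635--674, 2020.

\bibitem[MPT19]{MPT}
N.~Mok, J.~Pila, and J.~Tsimerman.
\newblock Ax--Schanuel for Shimura varieties.
\newblock {\em Ann. of Math. (2)}, 189:945--978, 2019.

\bibitem[Moo98]{moonen}
B.~Moonen.
\newblock Linearity properties of Shimura varieties, I.
\newblock {\em J. Algebraic Geom.}, 7:539--567, 1998.

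\bibitem[Noo95]{noot}
R.~Noot.
\newblock Abelian varieties: Galois representation and properties of ordinary reduction.
\newblock {\em Compos. Math.}, 97:161--171, 1995.

\bibitem[Orr21]{orr}
M.~Orr.
\newblock Unlikely intersections with Hecke translates of a special subvariety.
\newblock {\em J. Eur. Math. Soc.}, 23:1--28, 2021.

\bibitem[Phi95]{philippon}
P.~Philippon.
\newblock Sur des hauteurs alternatives, III.
\newblock {\em J. Math. Pures Appl.}, 74:345--365, 1995.

\bibitem[Pil11]{pila}
J.~Pila.
\newblock O-minimality and the Andr\'e--Oort conjecture for $\mathbb{C}^n$.
\newblock {\em Ann. of Math. (2)}, 173:1779--1840, 2011.

\bibitem[PW06]{PW}
J.~Pila and A.~J. Wilkie.
\newblock The rational points of a definable set.
\newblock {\em Duke Math. J.}, 133:591--616, 2006.

\bibitem[PR94]{PR}
V.~Platonov and A.~Rapinchuk.
\newblock {\em Algebraic groups and number theory}.
\newblock Academic Press, 1994.

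\bibitem[Tay20]{tayou}
S.~Tayou.
\newblock On the equidistribution of some Hodge loci.
\newblock {\em J. Reine Angew. Math.}, 762:167--194, 2020.

\bibitem[TT23]{TT}
S.~Tayou and N.~Tholozan.
\newblock Equidistribution of Hodge loci II.
\newblock {\em Compos. Math.}, 159:1--52, 2023.

\bibitem[Voi02]{voisin}
C.~Voisin.
\newblock {\em Th\'eorie de Hodge et g\'eom\'etrie alg\'ebrique complexe}.
\newblock Soci\'et\'e Math\'ematique de France, 2002.

\end{thebibliography}

\end{document}
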